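# Nonuniqueness in the Calderón problem for $L^p$ potentials via resonant inclusions and consequences for inverse scattering

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Dirichlet-to-Neumann map of $-\Delta+V$ does not determine a real potential $V\in L^p$ if $n\ge3$ and $p<n/2$, or if $n=2$ and $p=1$. Hence the known uniqueness theorems cover exactly the right range of exponents in every dimension. The counterexample is a wall of small resonant inclusions that no solution can cross. The Dirichlet problem for this wall is well posed, and its solutions are smooth when $n\ge 3$. For $n\ge3$ and $p<\min\{2,n/2\}$, a single wall works at all energies.

## 1. Introduction

The Calderón problem for the Schrödinger equation asks whether the boundary data of the solutions of $-\Delta u+Vu=0$ determine $V$. For $n\ge3$, uniqueness goes back to Sylvester and Uhlmann [18], and to Nachman, Sylvester, and Uhlmann [14] for bounded potentials. Chanillo [6] treated a class containing the small potentials of weak $L^{n/2}$. Uniqueness in $L^{n/2}$ is due to Lavine and Nachman (see [13], and [7] for a proof). In the plane, the method of Bukhgeim [4] was extended to $p>4/3$ by Blåsten, Tzou, and Wang [3], and recently to all $p>1$ by Cârstea and Wang [5]; see also Feizmohammadi [8]. These results leave open whether uniqueness persists for $1\le p<n/2$, and for $p=1$ in the plane.

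We answer this question negatively. The tool comes from Nguyen's study of approximate cloaking [16]. He showed that a small inclusion at the critical scaling is nearly invisible away from resonance, but scatters at order one when it is suitably tuned near a resonance [16, Proposition 4]. For cloaking this is an instability. Here it supplies inclusions that are negligible in $L^p$ and yet act on waves as strong repulsive potentials. Our results are the following.

a) Any smooth subdomain can be shielded exactly by a potential $W\le0$ with arbitrarily small $L^p$ norm, where $p<n/2$, or $p=1$ if $n=2$. Every solution vanishes behind the shield, whatever bounded potential is placed there (Theorem 1).

b) For these $p$, the pairs of potentials with identical Dirichlet-to-Neumann maps are dense in $L^p\times L^p$ (Corollary 1).

c) For $n\ge3$, shields also exist in weak $L^{n/2}$, with solutions in $W^{1,1}$ (Theorem 2).

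d) For $n\ge3$ and $p<\min\{2,n/2\}$, there is a wall that confines waves of all energies, so that the full scattering operator does not determine the potential (Theorem 3). This range of $p$ is optimal for confinement (Proposition 1).

The closest earlier counterexample is that of Greenleaf, Lassas, and Uhlmann [10]. It shields a region by a repulsive potential that blows up at least like the inverse square of the distance to a hypersurface. The confining potentials of [15] have the same kind of singularity, and none of these is locally integrable. Kenig and Nadirashvili [11] for $p=1$, and Koch and Tataru [12] for $p<n/2$, constructed $L^p$ potentials having a compactly supported solution. Wolff [19] disproved strong unique continuation in weak $L^{n/2}$. Such examples are designed for one solution, whereas the inverse problem involves all solutions at once. The recent counterexample for bounded measurable conductivities [17] concerns a different class of coefficients. To our knowledge, no counterexample with integrable potentials was known.

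We now give the precise setting. Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a smooth bounded domain. Let $D$ be a nonempty smooth open set with $\overline D\subset\Omega$, and put $\Sigma=\partial D$. Functions on $D$ are extended by zero. Consider
$$-\Delta u+Vu=0\ \text{ in }\Omega,\qquad u=f\ \text{ on }\partial\Omega. \tag{1.1}$$

**Definition 1.** Let $V\in L^1(\Omega)$ vanish near $\partial\Omega$ and let $f\in H^{1/2}(\partial\Omega)$. A *solution* of (1.1) is a function $u\in L^1(\Omega)$ such that $Vu\in L^1(\Omega)$, the equation holds in the sense of distributions, and $u$ is $H^1$ near $\partial\Omega$ with trace $f$. If there is exactly one solution for each $f$, we set $\Lambda_Vf=\partial_\nu u|_{\partial\Omega}$.

**Definition 2.** A real $W\in L^1(\Omega)$ that vanishes in $D$ and near $\partial\Omega$ is a *shield* if the following holds. For all $q\in L^\infty(D)$ and all $f$, problem (1.1) with $V=W+q$ has exactly one solution, and this solution vanishes in $D$.

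For a shield, the solution does not depend on $q$, and therefore
$$\Lambda_{W+q}=\Lambda_W\qquad\text{for all }q\in L^\infty(D).$$

**Theorem 1.** *Let $\tau>0$. Fix $1\le p<n/2$ if $n\ge3$, and $0\le\alpha<1$ if $n=2$. There is a shield $W\le0$, smooth off $\Sigma$ and supported within distance $\tau$ of $\Sigma$, whose solutions satisfy $\|u\|_{H^1(\Omega)}\le C\|f\|_{H^{1/2}}$ and $W|u|^2\in L^1(\Omega)$. Moreover:*

*i) if $n\ge3$, then $W\in L^r(\Omega)$ for all $r<n/2$, $\|W\|_{L^p}<\tau$, and both $u$ and $Wu$ belong to $C^\infty(\Omega)$;*

*ii) if $n=2$, then $\int_\Omega|W|\ln^\alpha(e+|W|)<\tau$.*

**Remark 1.** Uniqueness for (1.1) is proved among very weak solutions, while the solution obtained has finite energy, and is classical if $n\ge3$. The conclusion is thus the same for every intermediate notion of solution.

**Corollary 1.** *Let $1\le p<n/2$ if $n\ge3$, and $p=1$ if $n=2$. Given real $q_1,q_2\in L^p(\Omega)$ and $\tau>0$, there are real $V_1,V_2$ with $\|V_j-q_j\|_{L^p}<\tau$ for which (1.1) is well posed in $H^1(\Omega)$ and $\Lambda_{V_1}=\Lambda_{V_2}$.*

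If finite energy is not required, the critical scaling can be reached.

**Theorem 2.** *Let $n\ge3$ and $\tau>0$. Let $\Psi:[0,\infty)\to[0,\infty)$ be nondecreasing, with $\Psi(0)=0$ and $\Psi(t)=o(t^{n/2})$ as $t\to\infty$. There is a shield $W\le0$, with solutions in $W^{1,1}(\Omega)$, such that*
$$\sup_{t>0}\,t^{n/2}\,|\{|W|>t\}|\le C(n),\qquad\int_\Omega\Psi(|W|)<\tau .$$

The next two statements concern all energies simultaneously.

**Theorem 3.** *Let $n\ge3$, $1\le p<\min\{2,n/2\}$, and $\tau>0$. There is $W\le0$, smooth off $\Sigma$ and supported within distance $\tau$ of $\Sigma$, with $\|W\|_{L^p(\mathbb R^n)}<\tau$ and the following properties.*

*i) Let $\lambda\in\mathbb C$. If $u$ is integrable in a neighborhood of $\Sigma$ and solves $(-\Delta+W-\lambda)u=0$ there off $\Sigma$, then $u$ and $Wu$ are smooth across $\Sigma$ and vanish on $\Sigma$ to infinite order.*

*ii) For every real $q\in L^\infty(D)$, the operator $-\Delta+W+q$ is essentially self-adjoint on $C_c^\infty(\mathbb R^n\setminus\Sigma)$. Its wave operators relative to $-\Delta$ exist and do not depend on $q$. Hence neither does its scattering operator.*

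**Proposition 1.** *Let $n\ge3$ and $p\ge\min\{2,n/2\}$. If $V\in L^p(\mathbb R^n)$ is real, compactly supported, and locally bounded off $\Sigma$, then $-\Delta+V$ is not essentially self-adjoint on $C_c^\infty(\mathbb R^n\setminus\Sigma)$.*

**Remark 2.** Our walls hide their contents but are themselves visible. We do not decide whether $\Lambda_V=\Lambda_0$ forces $V=0$ for $p<n/2$. The quadratic forms of our operators have infinitely many negative directions, so the case of coercive forms is not addressed either.

The proofs start from one inclusion of radius $\varepsilon$ in the unit ball. Its relative distance to resonance is of order $\varepsilon$ for $n=3$ and $1/|\ln\varepsilon|$ for $n=2$, as in [16]. We choose the side of the resonance on which the Dirichlet-to-Neumann map of the ball is positive definite, although the potential is negative. We then place such balls in a family of cubes that shrink toward $\Sigma$. After the interiors of the balls are eliminated, the equation behaves like one with the potential $+\operatorname{dist}(x,\Sigma)^{-4}$. An estimate of Agmon type [1] gives exponential decay at $\Sigma$. In Theorems 1 and 3 this decay outweighs the resonant amplification inside the inclusions. That resonant wells produce point interactions, and that many point interactions produce an effective potential, are classical ideas [2, 9]. We use no limit theorem from that theory, since the shielding has to be exact.

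Section 2 contains the construction and the proofs of Theorem 1 and Corollary 1. Theorem 2, Theorem 3, and Proposition 1 are proved in Sections 3, 4, and 5.

## 2. Proof of Theorem 1

We first describe one inclusion. Let $B_r=\{|x|<r\}$, $\omega=|\partial B_1|$, and
$$G(r)=\frac1\omega\int_r^1s^{1-n}\,ds .$$
Fix a radial $\rho\in C_c^\infty(B_1)$ with $\rho\ge0$ and $\int\rho=1$, and put $\rho_\varepsilon=\varepsilon^{-n}\rho(\cdot/\varepsilon)$. Let $g=g_\varepsilon\in H^1_0(B_1)$ solve $-\Delta g=\rho_\varepsilon$. For $0<\varepsilon\le1/4$, set $\gamma=G(\varepsilon)\ge c\,\varepsilon^{2-n}$. The function $g$ is radial, $|g'|\le|G'|$, and
$$g=G\ \text{ outside }B_\varepsilon,\qquad \gamma\le g=\gamma+\varepsilon^{2-n}g_1(\cdot/\varepsilon)\le C\gamma\ \text{ in }B_\varepsilon. \tag{2.1}$$

Let $0<\beta\le1$, and assume $\beta\gamma\ge N$, where $N\ge2$ is a large constant fixed in Lemma 1. Define
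$$\psi=1-\beta g,\qquad U_{\varepsilon,\beta}=U=\frac{\rho_\varepsilon}{g-1/\beta},\qquad \mu=\frac1\beta+\beta\|g\|_{L^2(B_1)}^2,$$
with $U=0$ outside $B_\varepsilon$. Then $U$ is smooth, and
$$\Delta\psi+U\psi=0,\qquad \psi=1\ \text{ and }\ \partial_r\psi=\beta/\omega\ \text{ on }\partial B_1. \tag{2.2}$$
By (2.1),
$$0\le U\le\frac{N}{N-1}\frac{\rho_\varepsilon}{g},\qquad \int U\le\frac2\gamma,\qquad |\nabla^kU|\le C_k\varepsilon^{-2-k}\quad(k\ge0). \tag{2.3}$$

We next describe the wall. Put $d(x)=\operatorname{dist}(x,\Sigma)$ and fix an integer $m\ge2$. Consider the dyadic cubes $Q$ whose side satisfies $\ell_Q\le\min\{1,\operatorname{dist}(Q,\Sigma)^m\}$. The maximal ones partition $\mathbb R^n\setminus\Sigma$. Set $d_Q=\ell_Q^{1/m}$. For $0<\delta\le1/(2\sqrt n)$, let $\mathcal Q$ be the family of maximal cubes with $d_Q\le\delta$. Maximality gives
$$d_Q\le d\le3d_Q\ \text{ on }Q,\qquad \operatorname{osc}_Q(1/d)\le\sqrt n\qquad(Q\in\mathcal Q). \tag{2.4}$$
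Thus $\mathcal Q$ covers $\{0<d\le\delta\}$ and lies in $\{d\le3\delta\}$. In particular $\sum_{Q\in\mathcal Q}\ell_Q^n\to0$ as $\delta\to0$. There are at most $C2^{jn}$ cubes of side $2^{-j}$ in $\mathcal Q$, so
$$\sum_{d_Q\le t}e^{-c/d_Q}=O(t^k)\quad\text{as }t\to0,\ \text{ for all }c,k>0. \tag{2.5}$$

Let $x_Q$ be the center of $Q$, $a_Q=\ell_Q/4$, and $B_Q=B(x_Q,a_Q)$. Put $\beta_Q=\ell_Q^2d_Q^{-4}\le1$. Choose numbers $\varepsilon_Q\le 1/4$ such that $\gamma_Q=G(\varepsilon_Q)$ satisfies $\beta_Q\gamma_Q\ge N$. Write $\mu_Q$ for the corresponding value of $\mu$, and define
$$W(x)=-\sum_{Q\in\mathcal Q}a_Q^{-2}\,U_{\varepsilon_Q,\beta_Q}\Big(\frac{x-x_Q}{a_Q}\Big). \tag{2.6}$$
This function is smooth off $\Sigma$. By (2.3),
$$\int_Q|W|^r\le C_r(\varepsilon_Qa_Q)^{n-2r},\qquad \int_Q|W|\le2a_Q^{n-2}/\gamma_Q. \tag{2.7}$$

Theorems 1 and 2 will both be deduced from the following result, in which the radii $\varepsilon_Q$ are free.

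**Theorem 4.** *Let $m=2$, so that $\beta_Q=1$. Assume that $3\delta<\operatorname{dist}(\Sigma,\partial\Omega)$ and $W\in L^1$. Then $W1_{\Omega\setminus\overline D}$ is a shield. The map $f\mapsto u$ is bounded from $H^{1/2}(\partial\Omega)$ to $L^1(\Omega)$, and $u\in W^{1,1}(\Omega)$. For each $f$ there are $C,c>0$ such that, for all $Q\in\mathcal Q$,*
$$\|u\|_{H^1(Q)}^2+\int_Q|W||u|^2\le C\gamma_Q\,e^{-c/d_Q}. \tag{2.8}$$

### 2.1. Preliminaries

The first lemma says that the inclusion, seen from $\partial B_1$, is repulsive.

**Lemma 1.** *There are $N,c_0,C>0$, depending only on $n$ and $\rho$, with the following property. Assume $\beta\gamma\ge N$ and $|\lambda|\mu\le c_0$. For each $f\in H^{1/2}(\partial B_1)$, the problem*
$$\Delta u+(U+\lambda)u=0\ \text{ in }B_1,\qquad u=f\ \text{ on }\partial B_1$$
*has a unique solution $u\in H^1(B_1)$. Write the harmonic extension of $f$ as $b+h$, with $b$ constant and $h(0)=0$, and put $[f]^2=\beta|b|^2+\|\nabla h\|_{L^2}^2$. Then*
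$$\tfrac12[f]^2\le\operatorname{Re}\int_{\partial B_1}\partial_ru\,\bar f\le2[f]^2,\qquad\|u\|_{L^2}^2\le C\mu[f]^2. \tag{2.9}$$
*If $\lambda=0$ and $\beta=1$, then also*
$$\|u\|_{W^{1,1}}+\|Uu\|_{L^1}\le C[f],\qquad \|u\|_{H^1}^2+\int U|u|^2\le C\gamma[f]^2. \tag{2.10}$$

**Proof.** Let $X$ be the space of functions with zero mean on almost every sphere centered at $0$. The operator $-\Delta-U$ preserves both $X$ and its orthogonal complement, the radial functions.

*Step 1: There is no resonance in $X$.* For $v\in C_c^\infty(B_1)$, integration by parts gives
$$0\le\int\Big|\partial_rv-\frac{g'}{g}v\Big|^2=\int|\partial_rv|^2-\int\frac{\rho_\varepsilon}{g}|v|^2 .$$
By density, $\int\rho_\varepsilon|v|^2/g\le\int|\partial_rv|^2$ on $H_0^1(B_1)$. Also $\rho_\varepsilon/g\le C_1|x|^{-2}$. If $v\in X$, the Poincaré inequality on spheres therefore yields
$$\int\frac{\rho_\varepsilon}{g}|v|^2\le C_1\int\big(|\nabla v|^2-|\partial_rv|^2\big).$$
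Take $N$ so large that $\theta=\frac N{N-1}\frac{C_1}{1+C_1}<1$. The two inequalities and (2.3) give
$$\int U|v|^2\le\theta\int|\nabla v|^2\qquad\text{for }v\in H^1_0(B_1)\cap X. \tag{2.11}$$

*Step 2: The Dirichlet inverse $\mathcal G=(-\Delta-U)^{-1}$ exists and has norm at most $C\mu$ on $L^2(B_1)$.* On $X$ this follows from (2.11). Regular radial solutions are multiples of $\psi$, and $\psi(1)=1$, so the inverse also exists on radial functions.

Let $\phi$ be the radial solution on $(0,1]$ that equals $G$ for $r\ge\varepsilon$. Then $\omega r^{n-1}(\psi'\phi-\psi\phi')=1$. Hence on radial functions $\mathcal G$ has the kernel $\psi(r_-)\phi(r_+)$, where $r_-=\min\{|x|,|y|\}$ and $r_+=\max\{|x|,|y|\}$. For $r\le\varepsilon$ we have $\beta\gamma/2\le|\psi|\le C\beta\gamma$, and
$$|\phi(r)|=|\psi(r)|\,\Big|\frac{\gamma}{\psi(\varepsilon)}+\int_r^\varepsilon\frac{ds}{\omega s^{n-1}\psi(s)^2}\Big|\le C\gamma+\frac{C\,G(r)}{\beta\gamma}.$$
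Considering the cases $r_+\le\varepsilon$ and $r_+>\varepsilon$ separately, we obtain
$$|\psi(r_-)\phi(r_+)|\le C\big(G(r_+)+\beta g(x)g(y)\big).$$
The kernel $G(r_+)$ is that of the inverse Dirichlet Laplacian on radial functions. Thus $\|\mathcal G\|\le C(1+\beta\|g\|_{L^2}^2)\le C\mu$.

*Step 3: The case $\lambda=0$.* The solution is
$$u_0=b\psi+h+v,\qquad v=\mathcal G(Uh)\in H^1_0(B_1)\cap X.$$
Since $|h|\le C\varepsilon\|\nabla h\|_{L^2}$ in $B_\varepsilon$, we have $\int U|h|^2\le C\varepsilon^n\|\nabla h\|_{L^2}^2$. By (2.11),
$$\int U|v|^2\le\|\nabla v\|_{L^2}^2\le C\varepsilon^n\|\nabla h\|_{L^2}^2.$$
Green's formula and (2.2) give
$$\int_{\partial B_1}\partial_ru_0\,\bar f=\beta|b|^2+\int|\nabla h|^2-\int U(h+v)\bar h .$$
The last term is at most $C\varepsilon^n[f]^2$ in modulus. The condition $\gamma\ge N$ forces $\varepsilon$ to be small, so this is at most $\frac14[f]^2$ once $N$ is large.

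The formula for $u_0$ also gives $\|u_0\|_{L^2}^2\le C\mu[f]^2$. It gives (2.10) as well, because $\|g\|_{W^{1,1}}\le C$, $\|\nabla g\|_{L^2}^2=\int\rho_\varepsilon g\le C\gamma$, and $U\psi=-\beta\rho_\varepsilon$.

*Step 4: General $\lambda$.* The problem is equivalent to $u=u_0+\lambda\mathcal Gu$. For small $c_0$, Step 2 gives a unique solution, and $\|u\|_{L^2}\le2\|u_0\|_{L^2}$. Finally,
$$\Big|\int_{\partial B_1}\partial_ru\,\bar f-\int_{\partial B_1}f\,\partial_r\bar u_0\Big|=\Big|\lambda\int u\bar u_0\Big|\le Cc_0[f]^2 .$$
This proves (2.9) for small $c_0$. ∎

For a function $w$, let $\tilde w$ be the function obtained by replacing $w$ in each ball $B_Q$ by the harmonic function with the same boundary values.

**Lemma 2.** *There are $c_1,C>0$ such that the following holds. Let $Q\in\mathcal Q$ and $|\lambda|a_Q^2\mu_Q\le c_1$. If $w\in H^1(Q)$ solves $(-\Delta+W-\lambda)w=0$ in $B_Q$, then*
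$$\frac1C\int_Q\big(|\nabla\tilde w|^2+d_Q^{-4}|\tilde w|^2\big)\le\operatorname{Re}\int_Q\big(|\nabla w|^2+(W-\lambda)|w|^2\big)\le C\int_Q\big(|\nabla\tilde w|^2+d_Q^{-4}|\tilde w|^2\big).$$

**Proof.** Drop the index $Q$ from $a_Q$, $\beta_Q$, and let $b$ be the mean of $\tilde w$ on $B_Q$. Take $c_1\le c_0$. By (2.9) and scaling, the contribution of $B_Q$ to the middle term lies between $\frac12$ and $2$ times
$$\beta a^{n-2}|b|^2+\int_{B_Q}|\nabla\tilde w|^2 .$$
We have $\beta a^{-2}=16d_Q^{-4}$, $\beta\le1$, and $a^n|b|^2\le C\int_Q|\tilde w|^2$. By Poincaré's inequality,
$$\int_Q|\tilde w|^2\le C\Big(a^n|b|^2+a^2\int_Q|\nabla\tilde w|^2\Big).$$
On $Q\setminus B_Q$ we have $W=0$ and $w=\tilde w$. These facts give both bounds, apart from the term $-\operatorname{Re}\lambda\int_{Q\setminus B_Q}|w|^2$. Since $\mu_Q\ge1/\beta$, we have $|\lambda|\le16c_1d_Q^{-4}$, so this term is absorbed when $c_1$ is small. ∎

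To apply Lemma 2 we need cutoffs that are constant on each $B_Q$. Choose smooth $\zeta_Q$, supported in the interior of $Q$, with $0\le\zeta_Q\le1$, $\zeta_Q=1$ on $B_Q$, and $|\nabla\zeta_Q|\le C/\ell_Q$. For a real Lipschitz function $\chi_0$, set
$$\chi=\chi_0+\sum_{Q\in\mathcal Q}\big(\chi_0(x_Q)-\chi_0\big)\zeta_Q. \tag{2.12}$$
Then $\chi$ is constant on $B_Q$, and on $Q$ it satisfies
$$\inf_Q\chi_0\le\chi\le\sup_Q\chi_0,\qquad|\nabla\chi|\le C\sup_Q|\nabla\chi_0|.$$
Suppose that $u$ solves $(-\Delta+W-\lambda)u=0$ and that $\chi^2\bar u$ is an admissible test function. Then
$$\operatorname{Re}\int\big(|\nabla(\chi u)|^2+(W-\lambda)|\chi u|^2\big)=\int|\nabla\chi|^2|\tilde u|^2. \tag{2.13}$$
Moreover, $\chi u$ solves the equation in each $B_Q$, and $\widetilde{\chi u}=\chi\tilde u$.

Call $\lambda$ *admissible* if $|\lambda|a_Q^2\mu_Q\le c_1$ for all but finitely many $Q\in\mathcal Q$. The value $\lambda=0$ is always admissible. The next lemma is the main estimate.

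**Lemma 3.** *Let $O$ be $D$ or $\mathbb R^n\setminus\overline D$, let $\delta'>0$, and let $\lambda$ be admissible. Assume that $u\in L^1(O\cap\{d<\delta'\})$ solves $(-\Delta+W-\lambda)u=0$ in this set. Then there are $C,c>0$ such that*
$$\|\tilde u\|_{H^1(Q)}\le Ce^{-c/d_Q}$$
*for all $Q\in\mathcal Q$ with $Q\subset O$ and $d_Q$ sufficiently small.*

**Proof.** The function $u$ is smooth, since $W$ is smooth off $\Sigma$. Fix $\delta_1<\min\{\delta,\delta'/4\}$ such that Lemma 2 applies to all cubes with $d_Q\le\delta_1$. Only such cubes, contained in $O$, occur below.

*Step 1: A polynomial bound.* If $Q'\in\mathcal Q$ comes within distance $\ell_Q$ of $Q$, then (2.4) gives $d_{Q'}\ge d_Q/6$, so $\ell_{Q'}\ge6^{-m}\ell_Q$. The inclusion in $Q'$ is supported in $B(x_{Q'},\ell_{Q'}/16)$. Hence $W$ vanishes within distance $c\ell_Q$ of $Q\setminus B_Q$, where $c=c(m)>0$. Interior estimates for $\Delta+\lambda$ give
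$$\sup_{Q\setminus B_Q}|u|\le C\ell_Q^{-n}\|u\|_{L^1}. \tag{2.14}$$

*Step 2: A weighted estimate.* Let $0<\sigma\le1$ be a constant to be chosen, and let $s$ be large. For $t\ge0$, put
$$E_s(t)=e^{\sigma\min\{t,\,2s-t\}},\qquad F_s=(E_s-e^{-\sigma s})_+ .$$
Note that $F_s(t)=0$ for $t\ge3s$. Let $\vartheta$ be a Lipschitz cutoff with $\vartheta=1$ on $[0,\delta_1/2]$ and $\vartheta=0$ on $[\delta_1,\infty)$. Put $\chi_0=\vartheta(d)F_s(1/d)$ in $O$ and $\chi_0=0$ elsewhere, and define $\chi$ by (2.12). It is supported in finitely many cubes, all with $1/(9s)\le d_Q\le\delta_1$.

On the finitely many cubes with $d_Q>\delta_1/6$, the gradient $\nabla\chi$ is bounded independently of $s$. On the other cubes $\vartheta(d)=1$, and (2.4) gives $\sup_QE_s(1/d)\le e^{\sqrt n}\inf_QE_s(1/d)$. Therefore, on these cubes,
$$|\nabla\chi|\le C\sigma d_Q^{-2}\inf_QE_s(1/d)\le C\sigma d_Q^{-2}\big(\chi+e^{-\sigma s}\big),$$
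with $C$ independent of $\sigma$ and $s$. Put
$$I_s=\sum_Q\int_Q\big(|\nabla(\chi\tilde u)|^2+d_Q^{-4}|\chi\tilde u|^2\big)<\infty.$$
Recall that $\nabla\chi=0$ in the balls $B_Q$. Lemma 2, (2.13), and (2.14) give
$$\frac1CI_s\le\int|\nabla\chi|^2|\tilde u|^2\le C\sigma^2I_s+C_u\big(1+s^{k}e^{-2\sigma s}\big),$$
where $k$ depends only on $n$ and $m$, and $C_u$ is independent of $s$. Fix $\sigma$ small enough to absorb the first term on the right. Then $I_s$ and $\int|\nabla\chi|^2|\tilde u|^2$ are bounded independently of $s$. Hence so is $\int\chi^2(|\nabla\tilde u|^2+|\tilde u|^2)$.

For a fixed $Q$ with $d_Q\le\delta_1/6$ and for large $s$, we have $\chi\ge\frac12e^{\sigma/(3d_Q)}$ on $Q$. The lemma follows. ∎

**Lemma 4.** *In the setting of Lemma 3, assume that $\varepsilon_Q\ge\exp(-Md_Q^{-1/2})$ for some $M$ and all $Q$. Then all derivatives of $u$ and of $Wu$ are $O(e^{-c/d})$ as $d\to0$ in $O$.*

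**Proof.** Up to a constant, $\mu_Q$ is at most a fixed power of $1/(\varepsilon_Qd_Q)$. Lemma 3 and the second inequality in (2.9) therefore give $\|u\|_{L^2(Q)}\le Ce^{-c/d_Q}$, with a smaller $c$.

For $x$ close to $\Sigma$, put $r=\exp(-M'd(x)^{-1/2})$, where $M'$ is a large constant. The ball $B(x,r)$ meets a bounded number of cubes, each with $d_Q$ comparable to $d(x)$ and with $\varepsilon_Qa_Q\ge r$. By (2.3), $|\nabla^kW|\le C_kr^{-2-k}$ in this ball. Interior estimates at scale $r$ yield
$$|\nabla^ku(x)|\le C_kr^{-k-n/2}\|u\|_{L^2(B(x,r))}\le C_kr^{-k-n/2}e^{-c/d(x)}.$$
Every power of $1/r$ is absorbed by $e^{-c/(2d(x))}$. This proves the claim for $u$, and by Leibniz's rule for $Wu$. ∎

### 2.2. Proof of Theorem 4

Put $O=\Omega\setminus\overline D$ and $\lambda=0$. Only the cubes contained in $O$ are used.

*Step 1: Existence in $O$.* Let $\mathcal H$ be the Hilbert space of functions $w\in H^1(O)$ that are harmonic in every $B_Q$ and satisfy
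$$\|w\|_{\mathcal H}^2=\int_O\big(|\nabla w|^2+d^{-4}|w|^2\big)<\infty .$$
Its elements have zero trace on $\Sigma$. Let $\mathcal H_0\subset H_0^1(O)$ be the subspace with zero trace on $\partial\Omega$.

For $w\in\mathcal H$, let $Sw$ be obtained by replacing $w$ in each $B_Q$ by the solution of $(-\Delta+W)u=0$ with the same boundary values. This solution exists by Lemma 1. Define
$$\mathfrak a(w,z)=\int_{O\setminus\bigcup Q}\nabla w\cdot\nabla\bar z+\sum_Q\int_Q\big(\nabla Sw\cdot\nabla\overline{Sz}+W\,Sw\,\overline{Sz}\big).$$
By Lemma 2 and Poincaré's inequality in $H_0^1(O)$, this Hermitian form is bounded on $\mathcal H$ and coercive on $\mathcal H_0$.

Each $f$ has an $H^1$ extension supported in $\{d>3\delta\}$. The Lax–Milgram theorem thus gives $w\in\mathcal H$ with trace $f$ on $\partial\Omega$ such that $\mathfrak a(w,z)=0$ for all $z\in\mathcal H_0$, and $\|w\|_{\mathcal H}\le C\|f\|_{H^{1/2}}$.

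Set $u=Sw$. For $\varphi\in C_c^\infty(O)$, the difference $\varphi-S\tilde\varphi$ is a finite sum of functions in the spaces $H_0^1(B_Q)$, and $u$ solves the equation in each $B_Q$. Hence
$$\int_O\big(\nabla u\cdot\nabla\bar\varphi+Wu\bar\varphi\big)=\mathfrak a(w,\tilde\varphi)=0 .$$
So $u$ solves the equation in $O$. By (2.10), $\|u\|_{L^1(Q)}\le C\ell_Q^{n/2}\|w\|_{H^1(Q)}$. The Cauchy–Schwarz inequality gives $\|u\|_{L^1(O)}\le C\|f\|_{H^{1/2}}$.

*Step 2: Extension across $\Sigma$.* Lemma 3 now applies to $u$. Combine it with (2.10), and absorb the powers of $\ell_Q$ into the exponential. This gives (2.8) and
$$\|u\|_{W^{1,1}(Q)}+\|Wu\|_{L^1(Q)}\le Ce^{-c/d_Q}.$$
By (2.5), $u\in W^{1,1}(O)$, $Wu\in L^1(O)$, and $\int_{O\cap\{d<t\}}|u|=O(t^k)$ for every $k$.

Extend $u$ by zero to $D$. Let $\eta_t$ be smooth, equal to $0$ for $d\le t$ and to $1$ for $d\ge2t$, with $|\nabla^j\eta_t|\le Ct^{-j}$ for $j=1,2$. Then $\eta_tu\to u$ in $W^{1,1}(\Omega)$. Test the equation with $\eta_t\varphi$, where $\varphi\in C_c^\infty(\Omega)$. The terms containing derivatives of $\eta_t$ are bounded by $Ct^{-2}\int_{\{d<2t\}}|u|$, which tends to $0$. Thus $-\Delta u+Wu=0$ in $\Omega$. Since $u=0$ in $D$, it solves (1.1) with $V=W1_O+q$ for every $q\in L^\infty(D)$.

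*Step 3: Uniqueness.* Let $u$ be a solution in the sense of Definition 1, with $f=0$. Lemma 3 applies to $u$ in $O$. Take $\chi_0=\min\{1,(d/t-1)_+\}$ in $O$, and define $\chi$ by (2.12). Then $\chi\tilde u\in H^1_0(O)$. Lemma 2, (2.13), and (2.5) give
$$\int_O|\nabla(\chi\tilde u)|^2\le C\int_O|\nabla\chi|^2|\tilde u|^2\le Ct^{-2}\sum_{d_Q\le2t}e^{-c/d_Q}\longrightarrow0\qquad(t\to0).$$
By Poincaré's inequality, $\tilde u=0$ in $O$. By the uniqueness in Lemma 1, $u=0$ in $O$.

Extended by zero, $u$ is therefore a compactly supported distributional solution of $(-\Delta+q)u=0$ in $\mathbb R^n$, with $q$ bounded. Elliptic regularity and the classical unique continuation theorem for bounded potentials give $u=0$. ∎

### 2.3. Proofs of Theorem 1 and Corollary 1

Take $m=2$, and define $\varepsilon_Q$ by
$$\gamma_Q=\exp\big(d_Q^{-1/2}\big). \tag{2.15}$$
For small $\delta$, all the conditions of the construction hold and $3\delta<\tau$.

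*Case 1: $n\ge3$.* Here $\varepsilon_Q$ is comparable to $\exp(-d_Q^{-1/2}/(n-2))$, which is smaller than any power of $\ell_Q$ up to a constant. For $r<n/2$, (2.7) gives $\int_Q|W|^r\le C_r\ell_Q^n$. Hence $W\in L^r$, and $\|W\|_{L^p}<\tau$ for small $\delta$.

*Case 2: $n=2$.* Here $\varepsilon_Q=e^{-2\pi\gamma_Q}$, so $\ln(e+|W|)\le C\gamma_Q$ on $Q$. By (2.7),
$$\int_Q|W|\ln^\alpha(e+|W|)\le C\gamma_Q^{\alpha-1}\le C\ell_Q^2 .$$
The sum over $Q$ is less than $\tau$ for small $\delta$.

In both cases, Theorem 4 shows that $W1_{\Omega\setminus\overline D}$ is a shield. By (2.15), the right side of (2.8) is at most $Ce^{-c/(2d_Q)}$. Thus $W|u|^2\in L^1(\Omega)$ by (2.5), and $u\in H^1(\Omega)$ because we already know that $u\in W^{1,1}(\Omega)$. The bound $\|u\|_{H^1}\le C\|f\|_{H^{1/2}}$ follows from the closed graph theorem. For $n\ge3$, Lemma 4 shows that $u$ and $Wu$ are smooth across $\Sigma$. This proves Theorem 1.

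For Corollary 1, choose $D$ and real $q_1',q_2'\in L^\infty(D)$ with $\|q_j-q_j'\|_{L^p(\Omega)}<\tau/2$. Let $W$ be a shield from Theorem 1 with $\|W\|_{L^p}<\tau/2$, and take $V_j=W+q_j'$. ∎

## 3. Proof of Theorem 2

Take $m=2$ and $\delta$ small, and enumerate the cubes as $Q_1,Q_2,\dots$. Put $r_i=\varepsilon_{Q_i}a_{Q_i}$. In $Q_i$, the potential is supported in a ball of radius $r_i$ and satisfies $|W|\le C_2r_i^{-2}$, where $C_2$ depends only on $n$. Since $\Psi(t)=o(t^{n/2})$, we can choose the radii inductively so small that
$$\gamma_{Q_i}\ge N,\qquad r_{i+1}\le r_i/2,\qquad |B_1|\,r_i^n\,\Psi(C_2r_i^{-2})<2^{-i}\tau .$$
Then $\int\Psi(|W|)<\tau$, and
$$|\{|W|>t\}|\le|B_1|\sum_{r_i^2<C_2/t}r_i^n\le2|B_1|\,(C_2/t)^{n/2}.$$
In particular $W\in L^1$, since $n/2>1$ and $W$ has bounded support. Theorem 4 completes the proof. ∎

## 4. Proof of Theorem 3

We now use the wall (2.6) on both sides of $\Sigma$.

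*Step 1: Choice of the parameters.* We arrange that $\|W\|_{L^p}<\tau$, that the hypothesis of Lemma 4 on $\varepsilon_Q$ holds, and that $a_Q^2\mu_Q\to0$ as $\ell_Q\to0$. The last condition makes every $\lambda\in\mathbb C$ admissible.

*Case 1: $n=3,4$.* Take $m=2$ and use (2.15). The first two conditions were checked in Section 2.3. By (2.1), $\|g_\varepsilon\|_{L^2}^2\le C\ln(1/\varepsilon)$. Hence $a_Q^2\mu_Q\le Cd_Q^{4}d_Q^{-1/2}\to0$.

*Case 2: $n\ge5$.* Now $p<2$. Choose $m$ with $m(4-2p)\ge5$, and define $\varepsilon_Q$ by
$$\varepsilon_Q^{\,n-4}=d_Q^{\,4m-5}.$$
This satisfies the hypothesis of Lemma 4. Since $\beta_Q=d_Q^{2m-4}$, we have
$$\beta_Q\gamma_Q\ge c\,\beta_Q\varepsilon_Q^{4-n}=c\,d_Q^{1-2m}\ge N$$
for small $\delta$. By (2.1), $\|g_\varepsilon\|_{L^2}^2\le C\varepsilon^{4-n}$. Therefore
$$a_Q^2\mu_Q\le Cd_Q^4+Cd_Q^{2m}\,d_Q^{2m-4}\,d_Q^{5-4m}\le Cd_Q\to0.$$
Finally, (2.7) gives
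$$\int_Q|W|^p\le C\ell_Q^{n-2p}\varepsilon_Q^{n-4}=C\ell_Q^n\,d_Q^{m(4-2p)-5}\le C\ell_Q^n ,$$
so $\|W\|_{L^p}<\tau$ for small $\delta$.

*Step 2: Part i).* Apply Lemma 4 on each side of $\Sigma$.

*Step 3: Essential self-adjointness.* Since $q$ is bounded and real, we may assume $q=0$. Let $u\in L^2(\mathbb R^n)$ solve $(-\Delta+W\mp i)u=0$ off $\Sigma$. By part i), $u$ and $Wu$ are smooth, and the equation holds in all of $\mathbb R^n$. As $Wu$ has compact support, $u\in H^2(\mathbb R^n)$. Multiplying the equation by $\bar u$, integrating, and taking imaginary parts gives $u=0$. Both deficiency spaces are therefore trivial.

*Step 4: The wave operators.* Let $H_q$ be the closure of $-\Delta+W+q$. The operator on $C_c^\infty(\mathbb R^n\setminus\Sigma)$ is a direct sum with respect to $L^2(D)\oplus L^2(\mathbb R^n\setminus\overline D)$. Hence so is $H_q$, and its second summand does not involve $q$.

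Choose a smooth $\zeta$ that vanishes near $\overline D\cup\operatorname{supp}W$ and equals $1$ near infinity. Then $e^{itH_q}\zeta$ is independent of $q$. For a Schwartz function $\varphi$,
$$\Big\|\frac d{dt}\,e^{itH_q}\zeta e^{it\Delta}\varphi\Big\|_{L^2}=\big\|[\Delta,\zeta]e^{it\Delta}\varphi\big\|_{L^2}=O(|t|^{-n/2}),$$
which is integrable at infinity. Also $(1-\zeta)e^{it\Delta}\varphi\to0$ in $L^2$. Thus the strong limits of $e^{itH_q}e^{it\Delta}$ as $t\to\pm\infty$ exist and do not depend on $q$. ∎

## 5. Proof of Proposition 1

Suppose that $-\Delta+V$ is essentially self-adjoint on $C_c^\infty(\mathbb R^n\setminus\Sigma)$, with closure $H$. As in Section 4, $H$ commutes with multiplication by $1_D$. Every symmetric extension of the original operator is contained in $H$.

*Case 1: $p\ge2$.* The operator $-\Delta+V$ is defined and symmetric on $C_c^\infty(\mathbb R^n)$, so it is a restriction of $H$. Choose real $\varphi_1,\varphi_2\in C_c^\infty(\mathbb R^n)$ equal to $|x|^2$ and $1$, respectively, near $\overline D$. Then
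$$0=\langle1_DH\varphi_1,\varphi_2\rangle-\langle1_D\varphi_1,H\varphi_2\rangle=-2n|D|,$$
which is a contradiction.

*Case 2: $p\ge n/2$.* By Sobolev's inequality, $V$ is form bounded with respect to $-\Delta$, with relative bound zero. The form sum is a self-adjoint extension with form domain $H^1(\mathbb R^n)$, and it must equal $H$. A projection commuting with $H$ preserves its form domain. But multiplication by $1_D$ does not preserve $H^1(\mathbb R^n)$, which is again a contradiction. ∎
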